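# On the least number of fixed points of a Hamiltonian diffeomorphism for a given finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group. We determine, up to an absolute constant factor, the least number of periodic orbits of a non-degenerate Hamiltonian system on a closed weakly monotone symplectic manifold with fundamental group $G$. The answer is expressed through the homology of $G$ in degrees at most $2$.

In particular, we construct non-degenerate Hamiltonian diffeomorphisms of closed weakly monotone $8$-manifolds with a bounded number of fixed points, although the fundamental groups are finite and need arbitrarily many generators. This gives a negative answer to a question of Arnold, and to its weaker form stated by Ono and Pajitnov.

## 1. Introduction

Consider a closed connected symplectic manifold $M^{2n}$ and a smooth function $H:\mathbb R/\mathbb Z\times M\to\mathbb R$. We call $H$ *non-degenerate* if all fixed points of the time-one map of its Hamiltonian flow are non-degenerate. We write $p(H)$ for the number of its contractible $1$-periodic orbits. Arnold conjectured that
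$$p(H)\geq \mathcal M(M),\tag{1}$$
where $\mathcal M(M)$ is the least number of critical points of a Morse function on $M$.

Homological forms of (1) were first proved for monotone and weakly monotone manifolds [Fl, HS, On]. For all closed symplectic manifolds they are now known over $\mathbb Q$ [FO, LT], in positive characteristic [AB], and over $\mathbb Z$ with the grading reduced modulo twice the minimal Chern number [BX1, BX2, Re].

The Morse number also depends on the fundamental group. For a group $G$, let $d(G)$ be the least number of generators, and $D(G)$ the least total number of generators and relations in a presentation. As recorded in [OP], Arnold asked in 1997 whether
$$p(H)\geq D(\pi_1(M)).\tag{2}$$
Ono and Pajitnov also stated the weaker conjecture
$$p(H)\geq d(\pi_1(M)).\tag{3}$$
For weakly monotone $M$ with finite fundamental group they proved that $p(H)\geq\delta(\pi_1(M))$, where $\delta$ is the least number of generators of the augmentation ideal. This gives (3) for finite solvable and finite simple groups. Barraud [Bar] obtained a version of (3) in which orbits are counted with multiplicities. Dimitroglou Rizell and Golovko [DG] proved that the stable Morse number is a lower bound in the symplectically aspherical case.

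Inequality (1) was recently disproved by OpenAI. The examples of [OA1] have dimension $12$ and fundamental group $A_5^k$. They have more than $k$ fixed points, whereas $d(A_5^k)$ grows only logarithmically. The examples of [OA2] are simply connected, and the diffeomorphisms with one or two fixed points in [JY] are degenerate. To our knowledge, (2) and (3) have remained open.

In this paper we disprove both, and we find the quantity that replaces their right-hand sides for finite groups. Put
$$h(G)=\sup_S\ \frac{\dim H_0(G;S)+\dim H_1(G;S)+\dim H_2(G;S)}{\dim S},$$
where $S$ runs over the simple $\mathbb F_\ell[G]$-modules for all primes $\ell$. Let $\mathbf p(G)$ be the minimum of $p(H)$ over all closed weakly monotone manifolds with fundamental group $G$ and all non-degenerate $H$. We prove that there is an absolute constant $C$ such that
$$h(G)\ \leq\ \mathbf p(G)\ \leq\ C\,h(G)\qquad\text{for every finite group }G\tag{4}$$
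(Theorem 6.1). The lower bound follows directly from [OP]. The upper bound is new, and is realized in dimension $8$.

For $G=SL_2(\mathbb F_5)^k$ we have $h(G)\leq4$, while $d(G)\to\infty$. Hence **the number of non-degenerate fixed points admits no lower bound tending to infinity with $d(\pi_1(M))$, $D(\pi_1(M))$ or $\mathcal M(M)$**, even for weakly monotone $8$-manifolds with finite fundamental group (Theorem 6.2).

The main step is the construction of a symplectic $6$-manifold with fundamental group $G$ whose twisted Betti numbers are all bounded by a multiple of $h(G)$ (Theorem 4.1). We start with an algebraic surface and remove almost all of its middle homology by passing to the mapping torus of a suitable product of Dehn twists. We then multiply by a circle and kill the two new loops by symplectic sums.

Several of the tools have known origins. Section 2 uses the local-to-global method of Bass and Swan [Bas, Sw]. Section 3 adapts to coverings the use of Eichler transformations in the theory of vanishing lattices [Eb]. Mapping tori and symplectic sums were combined in dimension $4$ in [BK]. The use of direct powers of perfect groups and of stabilized Morse functions goes back to [CGK] and [Da]. The idea of inserting a stabilized Morse function at the poles of rotating spheres is taken from [OA1], where four spheres are used. In Section 5 we need only one.

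## 2. Chain complexes over the group ring of a finite group

From now on $G$ is a finite group and $R=\mathbb Z[G]$. The symbol $O(x)$ denotes a quantity bounded by a constant times $x$, where the constant is independent of $G$ and of all choices.

### 2.1. Normalized Betti numbers: definitions

Chain complexes consist of left $R$-modules. The letter $S$ always denotes a simple right $R$-module. Such a module is a finite vector space over some $\mathbb F_\ell$, and there are finitely many of them for each $\ell$.

**Definition 2.1.** For a complex $C_*$ and a homomorphism $A$ of free modules put
$$\beta_i(C_*;S)=\frac{\dim H_i(S\otimes_RC_*)}{\dim S},\qquad \operatorname{rk}_SA=\frac{\dim\operatorname{Im}(S\otimes_RA)}{\dim S}.$$
For a finite CW-complex $Y$ with a principal $G$-covering $\widetilde Y$ put
$$\beta_i(Y;S)=\beta_i(C_*(\widetilde Y);S),\qquad b(Y)=\sup_S\sum_i\beta_i(Y;S).$$
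Define $\beta_i(G;S)$ by means of a free resolution of $\mathbb Z$.

Thus $h(G)=\sup_S\sum_{i\le2}\beta_i(G;S)\geq1$. We abbreviate it to $h$.

The number $b(Y)$ is at most the number of cells of $Y$. If $\widetilde Y$ is the universal covering, then $\beta_i(Y;S)=\beta_i(G;S)$ for $i=0,1$. If moreover the module $\pi_2(Y)$ has $m$ generators, the Hopf exact sequence gives
$$\beta_2(G;S)\leq\beta_2(Y;S)\leq\beta_2(G;S)+m.\tag{5}$$
For a compact oriented manifold, duality gives $\beta_i(Y,\partial Y;S)=\beta_{\dim Y-i}(Y;S^*)$. In particular $b(\partial Y)\leq2b(Y)$.

### 2.2. Reduction of chain complexes

An *elementary change of basis* is a composition of substitutions $e_i\mapsto e_i+ae_j$ with $i\ne j$, $a\in R$. A vector of $R^m$ is *unimodular* if some $R$-linear form takes the value $1$ on it. By [Bas, Theorems 4.2 and 11.1], for $m\geq3$ every unimodular vector becomes the first basis vector after an elementary change of basis.

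**Lemma 2.2.** *Elementary changes of bases bring any homomorphism $A:R^n\to R^m$ to the form $\mathrm{Id}_k\oplus A'$, where $\operatorname{rk}_SA'<3$ for at least one $S$. In particular $k>\inf_S\operatorname{rk}_SA-3$.*

*Proof.* By induction it suffices to split off $\mathrm{Id}_1$ when $\operatorname{rk}_SA\geq3$ for all $S$. In this case $m,n\geq 3$. Let $B=\operatorname{Im}A$, and let $B_S\subset S^m$ be the image of $S\otimes A$. For $v\in B$ define $v_S:S\to B_S$ by $s\mapsto s\otimes v$. We make two observations.

First, let $\mathbb K_S=\operatorname{End}_R(S)$, and let $\mathcal T$ be a finite set of simple modules. By the density theorem, $R$ maps onto $\prod_{S\in\mathcal T}\operatorname{End}_{\mathbb K_S}(S)$. The images of the maps $v_S$ span $B_S$, and $(av)_S(s)=v_S(sa)$. Hence $B$ maps onto $\prod_{S\in \mathcal T}\operatorname{Hom}_{\mathbb K_S}(S,B_S)$.

Second, call $v_1,\dots,v_j\in B$ *independent at $S$* if the map $S^j\to S^m$, $(s_i)\mapsto\sum s_i\otimes v_i$, is injective. The kernel of this map is $\operatorname{Hom}_R(Q,S)$, where $Q$ is the quotient of the right module $R^j$ by the columns of the matrix with rows $v_i$. If independence holds at all $S$ of characteristic $2$, then $Q=2Q$. So $Q$ is finite, and independence fails at only finitely many $S$. If a single vector is independent at every $S$, then $Q=0$ and the vector is unimodular.

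Now choose $v\in B$ independent at all $S$ of characteristic $2$. Let $\mathcal T_1$ be the finite set where its independence fails. Choose $w\in B$ so that the pair $v,w$ is independent in characteristic $2$, and the vector $v+w$ is independent at all $S\in\mathcal T_1$. Let $\mathcal T_2$ be the finite set where the pair is not independent. Take $a\in R$ acting as $1$ on the modules of $\mathcal T_1$ and as $0$ on those of $\mathcal T_2\setminus\mathcal T_1$. Then $v+aw$ is independent at every $S$, so it is unimodular.

Write $v+aw=Ax$. Then $x$ is unimodular too, and Bass's theorem lets us assume $Ae_1=e_1$. Subtracting multiples of $e_1$ from the other basis vectors of the source splits off $\mathrm{Id}_1$. $\square$

**Corollary 2.3.** *Let $C_*$ be a based free complex of finite total rank. By elementary changes of bases and deletions of summands $R\xrightarrow{1}R$, it can be brought to a complex whose ranks $c_i$ satisfy*
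$$c_i\leq\sup_S\beta_i(C_*;S)+3+\min(c_{i-1},c_{i+1}).$$
*Only differentials between modules of rank at least $3$ are used for deletions.*

*Proof.* Apply Lemma 2.2 as long as some differential has $S$-rank at least $3$ for all $S$. The total rank decreases, so the process stops. We have $c_i=\beta_i(C_*;S)+\operatorname{rk}_S\partial_i+\operatorname{rk}_S\partial_{i+1}$ for every $S$. Choosing $S$ with $\operatorname{rk}_S\partial_{i+1}<3$ gives the bound with $c_{i-1}$. Choosing $S$ with $\operatorname{rk}_S\partial_i<3$ gives the other one. $\square$

**Remark 2.4.** Let $\mu_i(G)$ be the least rank of the $i$-th term of a free resolution of $\mathbb Z$, as in [OP]; thus $\mu_1=\delta$. Applying the corollary to a resolution truncated in degree $3$ gives $h\leq1+\mu_1(G)+\mu_2(G)=O(h)$. So $h(G)$ may be replaced by $1+\mu_1(G)+\mu_2(G)$ in (4), at the cost of changing the constants.

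## 3. Vanishing cycles on the covering space

### 3.1. The linear system

By Serre's construction [Se], $G$ acts freely on a smooth complete intersection of complex dimension $3$. The quotient $X_0$ is projective, with $\pi_1(X_0)=G$ and $\pi_2(X_0)=\mathbb Z$. Let $\pi:X\to X_0$ be the blow-up of one point, and let $E\cong\mathbb{CP}^2$ be the exceptional divisor. Then $\pi_1(X)=G$, and $\pi_2(X)\cong\mathbb Z\oplus R$ has two generators.

Take an ample divisor $\mathcal A$ on $X_0$ and put
$$\mathcal L=\pi^*(2j\mathcal A-K_{X_0})-4E .$$
Then $\mathcal L|_E=\mathcal O(4)$, and
$$K_X+\mathcal L=2(j\pi^*\mathcal A-E).\tag{6}$$

Fix $x_0\notin E$ and put $m=|G|+3$. For large $j$ the divisor $\mathcal L$ is very ample. Moreover its sections realize all jets of a given order at $x_0$, and the sections with zero jet have no other common zero. By finite determinacy and Bertini's theorem, we may therefore fix $j$ so that $|\mathcal L|$ contains a surface whose only singularity is a node, and a surface whose only singularity is
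$$x^2+y^3+z^{6m+1}=0.\tag{7}$$

Let $\mathcal U\subset|\mathcal L|$ be the set of smooth members. Its complement, the discriminant, is an irreducible hypersurface whose general point is a surface with one node. Let $\mathcal V\subset|\mathcal L|$ be the Zariski open set of members that cut a smooth quartic curve on $E$. By Bertini's theorem, $\mathcal V$ meets the discriminant.

Fix $F\in\mathcal U\cap\mathcal V$. By the Lefschetz theorem $\pi_1(F)=G$. Put $\Pi=\pi_2(F)=H_2(\widetilde F)$. The intersection form of $\widetilde F$ gives a Hermitian form
$$\langle x,y\rangle=\sum_{g\in G}(x\cdot gy)\,g\in R,$$
which is $R$-linear in $x$. Let $\Gamma$ be the image of the monodromy action of $\pi_1(\mathcal U)$ on $\Pi$. It consists of $R$-linear isometries.

A path in $\mathcal U$ from $F$ to a one-nodal surface determines a vanishing sphere in $F$. Its lifts to $\widetilde F$ are disjoint, and their classes are $\pm g\alpha$, $g\in G$. Let $\Delta\subset\Pi$ be the set of all classes obtained in this way. Let $U$ denote the hyperbolic plane over $\mathbb Z$.

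**Lemma 3.1.**

1. *The group $\Gamma$ is generated by the involutions $s_\alpha(x)=x+\langle x,\alpha\rangle\alpha$, $\alpha\in\Delta$.*
2. *The set $\Delta$ generates an $R$-submodule $V$ as an abelian group, and $\Pi/V\cong\pi_2(X)$.*
3. *The group $\Gamma$ preserves $\Delta$ and acts transitively on $\Delta/\pm1$.*
4. *There is a sublattice $\Lambda\cong U^{2m}$ of $\Pi$ such that $\langle x,y\rangle=x\cdot y$ for $x,y\in\Lambda$, and every vector of $\Lambda$ of square $-2$ lies in $\Delta$.*

*Proof.* (1) The group $\pi_1(\mathcal U)$ is generated by meridians of the discriminant. Their action is given by the Picard–Lefschetz formula.

(2) Lift a Lefschetz pencil through $F$ to $\widetilde X$. The map $H_2(\widetilde F)\to H_2(\widetilde X)$ is onto, and its kernel is generated by the vanishing cycles; see [La]. The presence of several nodes in one fibre does not affect that argument.

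(3) Consider the pairs formed by a one-nodal surface and a lift of its node to $\widetilde X$. They form a non-empty Zariski open subset of a projective bundle over $\widetilde X$, so they form a connected manifold. Two elements of $\Delta$ determine two such pairs. Join them by a path and push its projection off the discriminant. Together with the two original paths, this gives a loop in $\mathcal U$ carrying one class to the other up to sign.

(4) The Milnor lattice of (7) is even and unimodular, of rank $12m$ and signature $-8m$. So it contains $U^{2m}$. Ebeling's theorem [Eb] says that for an isolated surface singularity in $\mathbb C^3$ that is not of hyperbolic type $T_{p,q,r}$, the vanishing cycles are exactly the vectors of square $-2$ having product $1$ with some lattice vector. For (7) these are all the vectors of square $-2$.

Identify $F$, along a path in $\mathcal U$, with a smooth surface close to the one with singularity (7). The Milnor fibre has $|G|$ disjoint lifts to $\widetilde F$; choose one. Its homology injects into $\Pi$ by unimodularity, and is orthogonal to its translates. A Morsification inside $|\mathcal L|$ shows that a distinguished basis lies in $\Delta$. The corresponding $s_\alpha$ restrict to the usual reflections of the Milnor lattice. Hence all vanishing cycles of the singularity lie in $\Delta$. $\square$

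### 3.2. The set of vanishing classes

The next proposition says that $\Delta$ fills the whole of $V$, up to an error with two generators.

**Proposition 3.2.** *There are $e,f\in V$ such that every $v\in V$ is congruent modulo $Re+Rf$ to an element of $\Delta$.*

*Proof.* By a *pair* we mean $(e,f)\in\Lambda^2$ with $e\cdot e=f\cdot f=0$ and $e\cdot f=1$. Orthogonality refers to $\langle\ ,\ \rangle$.

*Step 1. Given two elements of $\Pi$ and two pairs, there is a pair orthogonal to all of them.*

The lattice $U^2$ is the lattice of integral $2\times2$ matrices with the quadratic form $2\det$. Multiplication by $SL_2(\mathbb Z)$ on both sides makes any matrix diagonal. So any vector of $U^2$ is orthogonal to a summand $U$. Iterating, the kernel of any linear form on $U^i$ contains a copy of $U^{i-1}$. We have to annihilate $2|G|+4<2m$ linear forms on $\Lambda$, so the claim follows.

*Step 2. The groups $J(e)$.*

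For an isotropic $e\in\Lambda$, let $J(e)$ be the set of $w\in\Pi$ orthogonal to $e$ for which some $\tau\in\Gamma$ satisfies
$$\tau e=e,\qquad \tau x\equiv x+\langle x,e\rangle w\pmod{Re}\quad\text{for all }x\in\Pi.\tag{8}$$
Such a $\tau$ fixes every vector orthogonal to $e$ modulo $Re$. Composing and inverting these maps therefore shows that $J(e)$ is a subgroup. Conjugating them gives $\gamma J(e)=J(\gamma e)$ whenever $\gamma\in\Gamma$ and $\gamma e\in\Lambda$.

Suppose $\alpha\in\Lambda$ has square $-2$ and is orthogonal to $e$. Then $\alpha$ and $\alpha+e$ lie in $\Delta$, and
$$s_{\alpha+e}(x)\equiv s_\alpha(x)+\langle x,e\rangle\alpha\pmod{Re}.$$
So $\tau=s_{\alpha+e}s_\alpha$ satisfies (8) with $w=\alpha$. Thus $\alpha\in J(e)$.

*Step 3. If the pairs $(e,f)$ and $(e',f')$ are orthogonal to $w$, and $w\in J(e)$, then $w\in J(e')$.*

Let $u,u'\in\Lambda$ be isotropic and orthogonal to $w$, with $u\cdot u'=1$. Then $s_{u'-u}\in\Gamma$ fixes $w$ and sends $u$ to $u'$. So $w\in J(u)$ implies $w\in J(u')$. Choose a pair $(e'',f'')$ orthogonal to $w$ and to both given pairs. Apply this observation along the sequence
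$$e,\quad f+f'',\quad e'',\quad f'+f'',\quad e'.$$

*Step 4. Conclusion.*

Let $\mathcal J$ be the set of $w$ such that $w\in J(e)$ for one, hence for every, pair $(e,f)$ orthogonal to $w$. Using a pair orthogonal to two given vectors, we see that $\mathcal J$ is a subgroup.

Let $w\in\mathcal J$ and $\alpha\in\Delta$, and choose a pair $(e,f)$ orthogonal to both. Then $s_\alpha$ fixes this pair, so $s_\alpha w$ is orthogonal to it and lies in $J(e)$. Hence $\mathcal J$ is $\Gamma$-invariant. By Step 2 it contains an element of $\Delta$. Lemma 3.1(2),(3) now gives $V\subset\mathcal J$.

Fix a pair $(e,f)$. Both vectors lie in $V$: for instance $e=(\alpha+e)-\alpha$ with $\alpha$ as in Step 2. For $v\in V$, the vector
$$w=v-\langle v,f\rangle e-\langle v,e\rangle f$$
lies in $V$ and is orthogonal to the pair. So there is a $\tau$ satisfying (8). Since $f-e\in\Delta$, we have $\tau(f-e)\in\Delta$. Finally $\tau(f-e)\equiv w\equiv v$ modulo $Re+Rf$. $\square$

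### 3.3. The choice of the vanishing cycles

For $\alpha_1,\dots,\alpha_k\in\Pi=\pi_2(F)$, denote by $F(\alpha_1,\dots,\alpha_k)$ the result of attaching $3$-cells to $F$ along these classes.

**Proposition 3.3.** *There are $\alpha_1,\dots,\alpha_k\in\Delta$ such that $b(F(\alpha_1,\dots,\alpha_k))=O(h)$.*

*Proof.* By duality, $\beta_i(F;S)\leq h$ for $i\neq2$. By Corollary 2.3, $C_*(\widetilde F)$ is chain equivalent to a free complex $C_*$ in degrees $0,\dots,4$ with $c_0,c_1,c_3,c_4=O(h)$.

Choose generators $v_1,\dots,v_n$ of $V$ and represent them by cycles. This gives a map $A:R^n\to C_2$. The space $F'=F(v_1,\dots,v_n)$ has $\pi_2(F')\cong\pi_2(X)$. So (5) gives, for every $S$,
$$h+2\ \geq\ \beta_2(F';S)\ \geq\ c_2-c_1-c_3-\operatorname{rk}_SA .$$
By Lemma 2.2, the image of $A$ contains cycles $z_1,\dots,z_k$ that form part of a basis of $C_2$, with $c_2-k=O(h)$.

Fix cycles representing the classes $e,f$ of Proposition 3.2. Adding $R$-multiples of them to the $z_i$, we obtain cycles representing classes $\alpha_i\in\Delta$. The map $R^k\to C_2$ changes by a map that factors through $R^2$. Its $S$-rank is therefore still at least $k-2$ for every $S$. Consequently
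$$b(F(\alpha_1,\dots,\alpha_k))\leq\sum_ic_i+k-2(k-2)=\sum_{i\neq2}c_i+(c_2-k)+4=O(h).\qquad\square$$

## 4. Symplectic six-manifolds with a given fundamental group

**Theorem 4.1.** *For every finite group $G$ there is a closed spin symplectic $6$-manifold $M$ with $\pi_1(M)\cong G$ and $b(M)=O(h(G))$.*

We use Gompf's symplectic sum [Go, Theorem 1.4]. Suppose a closed symplectic manifold $N$ is symplectically embedded, with codimension $2$, in two closed symplectic manifolds, and that the normal Euler classes are opposite. Remove tubular neighbourhoods of the two copies. Glue the boundaries by any isomorphism of circle bundles over $N$ that reverses the orientation of the fibres. The result is symplectic, and the forms are unchanged away from the two copies of $N$.

If both manifolds are spin and $H^*(N;\mathbb Z)$ is torsion free, the gluing can be chosen so that the sum is spin [Go, Proposition 1.2]. Indeed, the two spin structures on the circle bundle differ by a class from $H^1(N;\mathbb Z/2)$. Twisting the gluing by a map $N\to S^1$ removes this difference.

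### 4.1. The mapping torus

Choose paths to the discriminant that define the classes $\alpha_i$ of Proposition 3.3. By general position they may be taken inside $\mathcal V$. At the end of each path attach a small holomorphic disc transverse to the discriminant. Thickening this configuration gives a smooth map $\zeta\mapsto F_\zeta$ from a disc $\mathbb D$ to $\mathcal V$, meeting the discriminant at exactly $k$ interior points.

The manifold
$$L=\{(x,\zeta)\in X\times\mathbb D: x\in F_\zeta\}$$
is a Lefschetz fibration over $\mathbb D$, homotopy equivalent to $F(\alpha_1,\dots,\alpha_k)$. Its boundary $Y$ fibres over $\partial\mathbb D$ with fibre $F$. Put
$$M_0=Y\times S^1\subset X\times T^2,\qquad T^2=\partial\mathbb D\times S^1,$$
and pull back the $G$-covering from $X$. Then
$$b(M_0)=2b(Y)\leq4b(L)=O(h).\tag{9}$$
The inclusion into $X\times T^2$ induces an isomorphism $\pi_1(M_0)\cong G\times\mathbb Z^2$.

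Let $\omega$ be a Kähler form on $X$, and let $t,s$ be the coordinates on $T^2$. On $M_0$ we have
$$(\omega+dt\wedge ds)^3=3\,\omega^2\wedge dt\wedge ds\neq0,$$
so $M_0$ is symplectic. By adjunction, the first Chern class of the tangent bundle along the fibres is the restriction of $-(K_X+\mathcal L)$. So $M_0$ is spin by (6).

Put $N=M_0\cap(E\times T^2)$. The smooth quartic curves $F_\zeta\cap E$ form a bundle over the whole of $\mathbb D$. Trivialize it as $\Sigma\times\mathbb D$, where $\Sigma$ has genus $3$. Thus $N\cong\Sigma\times T^2$.

The normal bundle of $N$ is the restriction of $\mathcal O(E)$, which extends over $\Sigma\times\mathbb D\times S^1$. It is therefore pulled back from $\Sigma$, where it has degree $-4$.

On $\Sigma\times\mathbb D$, the form $\omega$ is cohomologous to the pull-back $\omega_\Sigma$ of its restriction to one fibre. Both forms are positive on the fibres. Hence the forms
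$$(1-\lambda)\omega+\lambda\omega_\Sigma+dt\wedge ds,\qquad0\le\lambda\le1,$$
are cohomologous and symplectic on $N$. By Moser's theorem, $N$ is symplectomorphic to a product of surfaces, by a map isotopic to the chosen trivialization.

Since $E$ is simply connected, the image of $\pi_1(N)$ in $\pi_1(M_0)$ is $\{1\}\times\mathbb Z^2$.

### 4.2. An auxiliary manifold

**Lemma 4.2.** *There are a closed spin $6$-manifold $Z$ and a submanifold $\Sigma\times T^2\subset Z$, both independent of $G$, with the following properties.*

1. *The complement of the submanifold is simply connected.*
2. *Its normal bundle is pulled back from $\Sigma$, where it has degree $4$.*
3. *$Z$ has symplectic forms restricting to product forms on $\Sigma\times T^2$, with any prescribed positive areas of the two factors.*

*Proof.* Let $q$ be a general polynomial of degree $4$ and let $\varepsilon>0$ be small. The closure $Q\subset\mathbb{CP}^3$ of the surface
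$$xyz+\varepsilon q(x,y,z)=1$$
is a smooth quartic, hence spin. Its curve at infinity $\Sigma$ is smooth, of genus $3$ and self-intersection $4$. The complement $Q\setminus\Sigma$ is diffeomorphic to the Milnor fibre of $x^4+y^4+z^4$, so it is simply connected.

Let $\Omega$ be the holomorphic residue form on $Q$, and let $\omega_{FS}$ be the Fubini–Study form. The closed form $\omega_{FS}+\operatorname{Re}\Omega$ tames the complex structure. So it is symplectic, and positive on $\Sigma$.

For $\varepsilon=0$ the affine surface contains the torus $|x|=|y|=|z|=1$. On this torus $\omega_{FS}$ vanishes, and $\Omega=dx\wedge dy/xy$ is a real area form. For small $\varepsilon$ we therefore obtain a nearby torus $T\subset Q\setminus\Sigma$ which is symplectic for $\omega_{FS}+\operatorname{Re}\Omega$. It is also totally real, so its normal bundle is trivial.

Let $Q'$ be an elliptic K3 surface with a regular fibre $T'$ whose complement is simply connected. Let $Z$ be a spin symplectic sum of $Q\times T^2$ and $T\times Q'$ along
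$$T\times T^2\cong T\times T'.$$
The areas of $\Sigma$ and $T^2$ can be prescribed by rescaling $Q$ and $T^2$, and then $Q'$. This does not change the smooth pair $(Z,\Sigma\times T^2)$.

By van Kampen's theorem, gluing in $T\times(Q'\setminus T')$ kills the meridian of $T$ and the group $\pi_1(T^2)$, and adds no generators. Hence $\pi_1(Z\setminus(\Sigma\times T^2))=\pi_1(Q\setminus\Sigma)=1$. $\square$

### 4.3. Proof of Theorem 4.1

Let $M=M_0^\circ\cup Z^\circ$ be a spin symplectic sum of $M_0$ and $Z$ along $N\cong\Sigma\times T^2$. Here the superscript $\circ$ denotes the complement of a tubular neighbourhood. Since $Z^\circ$ is simply connected,
$$\pi_1(M)=\pi_1(M_0)/\langle\!\langle\pi_1(N)\rangle\!\rangle=G.$$
The universal covering of $M$ restricts on $M_0^\circ$ to the covering pulled back from $X$. The Gysin and Mayer–Vietoris sequences give
$$b(M)\leq b(M_0)+b(N)+b(Z^\circ)+b(\partial Z^\circ).$$
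The manifolds $N$, $Z^\circ$ and $\partial Z^\circ$ do not depend on $G$, so the last three terms are $O(1)$. The theorem follows from (9). $\square$

## 5. Hamiltonian diffeomorphisms of $M\times S^2$

**Theorem 5.1.** *Let $M$ be a closed connected symplectic $6$-manifold with finite fundamental group $G$. Then $M\times S^2$, with a product form, carries a non-degenerate Hamiltonian whose time-one map has $O(b(M))$ fixed points. All the corresponding orbits are contractible.*

### 5.1. Two Morse-theoretic lemmas

We use the handle moves from the proof of the $s$-cobordism theorem [Ke].

**Lemma 5.2.** *The manifold $M$ is a union $W_-\cup W_+$ of two handlebodies glued along their boundaries. Each has one $0$-handle and only handles of index at most $3$. Moreover $\pi_1(W_\pm)\to\pi_1(M)$ is an isomorphism, and $b(W_\pm)=O(b(M))$.*

*Proof.* Take a handle decomposition ordered by index, with one $0$-handle and one $6$-handle. Apply Lemma 2.2 to write $\partial_3=\mathrm{Id}_k\oplus A'$, with $\operatorname{rk}_{S_0}A'<3$ for some $S_0$. The $3$-handles are attached to a level with fundamental group $G$. So the change of basis in degree $3$ is realized by handle slides. The change in degree $2$ need not be realized.

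Let $W_-$ consist of the handles of index at most $2$ and the first $k$ handles of index $3$. Let $W_+$ consist of the remaining handles, turned upside down. Both have fundamental group $G$.

For every $S$ we have $\beta_i(W_-;S)=\beta_i(M;S)$ for $i\le1$, and $\beta_i(W_-;S)=0$ for $i\geq3$. Also $\beta_2(W_-;S_0)\leq\beta_2(M;S_0)+3$. The alternating sum of the $\beta_i(W_-;S)$ does not depend on $S$. Hence $b(W_-)=O(b(M))$. Duality and the exact sequence of $(M,W_-)$ give $b(W_+)\leq b(M)+b(W_-)$. $\square$

**Lemma 5.3.** *Let $W$ be one of these handlebodies. Let $f$ be a Morse function defining its handle decomposition, constant and maximal on $\partial W$. Then there is a Morse function $\Phi$ on $W\times\mathbb C$ with $O(b(W))$ critical points, equal to $f-|z|^2/2$ outside a compact subset of $\operatorname{int}W\times\mathbb C$.*

*Proof.* Put $\Phi_0=f-|z|^2/2$. Choose $a<\min f$, and choose $a'<f(\partial W)$ above all critical values of $f$. The set $\Phi_0^{-1}[a,a']$ is a compact $8$-dimensional cobordism with lower end $W\times S^1$. Its side boundary, lying over $\partial W$, is a product.

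The handles of this cobordism are the products of the handles of $W$ with a $2$-disc. They have indices $2,\dots,5$, and exactly one has index $2$. Their chain complex is $C_*(\widetilde W)$ shifted by two.

The $2$-handle kills the factor $S^1$. All handles have dual index at least $3$. So every level above the $2$-handle is connected and has fundamental group $G$.

We can now carry out the reduction of Corollary 2.3 geometrically. It does not use the differential into the rank-one module of degree $2$. Elementary changes of bases in degrees $3,4,5$ are realized by handle slides. For $i=3,4$, a summand $R\xrightarrow1R$ in degrees $i+1,i$ corresponds to spheres of dimensions $i$ and $7-i$ in a $7$-dimensional level, with intersection number $1\in R$. Both dimensions are at least $3$. The Whitney trick therefore applies, and the two handles cancel.

By Corollary 2.3, $O(b(W))$ handles remain. All moves take place in the interior of the cobordism. So the final decomposition is given by a Morse function equal to $\Phi_0$ near the whole boundary. Extend it by $\Phi_0$. $\square$

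### 5.2. Proof of Theorem 5.1

Choose a Morse function $f$ on $M$ adapted to Lemma 5.2, with the common boundary as its zero level. Shrink the two handlebodies slightly, so that
$$W_-=\{f\leq-c\},\qquad W_+=\{f\geq c\},$$
where $c>0$ and $[-c,c]$ contains no critical value. Apply Lemma 5.3 to $f|_{W_-}$ and to $-f|_{W_+}$. We obtain Morse functions $\Phi_\pm$ on $W_\pm\times\mathbb C$ with $O(b(M))$ critical points, equal to $f\pm|z|^2/2$ outside compact sets.

Replace $f$ by $r^2f$, and $\Phi_\pm$ by $r^2\Phi_\pm(x,z/r)$, for small $r>0$. We may then assume that these compact sets lie in $\operatorname{int}W_\pm\times B$, where $B=\{|z|^2/2<1/3\}$.

Give $S^2$ the area $2\pi$, and let $\rho:S^2\to[0,1]$ generate the $2\pi$-periodic rotation. The caps $\{\rho<1/3\}$ and $\{\rho>2/3\}$ are symplectomorphic to $B$, with $|z|^2/2=\rho$ and $|z|^2/2=1-\rho$ respectively. Choose:

- a smooth function $\sigma:M\to[-1,1]$ depending only on $f$, equal to $\pm1$ on $W_\pm$;
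- a smooth function $\kappa$ on $[0,1]$ with $|\kappa'|\leq1$, equal to $\rho$ on $[0,1/3]$ and to $1-\rho$ on $[2/3,1]$.

For small $\epsilon>0$ put
$$H_0=\epsilon f+\pi\rho-(\pi-\epsilon)\,\sigma\,\kappa(\rho).$$

The flow $\phi^t_{H_0}$ preserves $f$ and $\rho$. In time one it rotates the $S^2$-component through the angle
$$\partial H_0/\partial\rho\in[\epsilon,2\pi-\epsilon].$$
Thus all fixed points lie over the poles. There $\kappa=0$, and the flow is that of $\epsilon f$. A smooth vector field on a compact manifold has no non-constant orbits of sufficiently small period [Yo]. So for small $\epsilon$ all fixed points of $\phi^1_{H_0}$ lie in the four invariant regions $W_\pm\times(\text{cap})$.

On each of these regions, substitution gives
$$H_0=\epsilon\,(f\pm|z|^2/2)+2\pi\nu\,|z|^2/2+\mathrm{const},\qquad\nu\in\{-1,0,1\},$$
where the sign is that of $W_\pm$. The middle term generates a whole number of turns. Hence on this region $\phi^1_{H_0}$ equals the time-one map of $\epsilon(f\pm|z|^2/2)$.

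Consider on the region the isotopy
$$\psi_t=\big(\phi^t_{\epsilon(f\pm|z|^2/2)}\big)^{-1}\circ\phi^t_{\epsilon\Phi_\pm}.$$
It is generated by a Hamiltonian with compact support in the interior. Perform these four isotopies simultaneously, and extend by the identity.

The Hamiltonian diffeomorphism $\phi^1_{H_0}\circ\psi_1$ has no fixed points outside the four regions. On each of them it equals $\phi^1_{\epsilon\Phi_\pm}$. For small $\epsilon$ its fixed points are exactly the critical points of $\Phi_\pm$, and they are non-degenerate. Their number is
$$2\big(\#\operatorname{Crit}\Phi_-+\#\operatorname{Crit}\Phi_+\big)=O(b(M)).$$

Under the isotopy $\phi^t_{H_0}\circ\psi_t$, a fixed point $(x,z)$ stays in $\{x\}\times B$. So its orbit is contractible. A reparametrization of time makes the generating Hamiltonian $1$-periodic. $\square$

## 6. Estimates for the least number of fixed points

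Recall that $M^{2n}$ is weakly monotone if no class $A\in\pi_2(M)$ of positive symplectic area satisfies $3-n\leq c_1(A)<0$.

### 6.1. Arbitrary finite groups

**Theorem 6.1.** *There is a constant $C$ such that the following holds for every finite group $G$.*

1. *If $M$ is closed and weakly monotone, and $\pi_1(M)\cong G$, then $p(H)\geq h(G)$ for every non-degenerate $H$.*
2. *There are a closed weakly monotone $8$-manifold with fundamental group $G$ and a non-degenerate Hamiltonian on it whose time-one map has at most $C\,h(G)$ fixed points, all with contractible orbits.*

*Proof.* (1) Ono and Pajitnov [OP, Proposition 5.2 and Theorem 5.6] prove that, on a weakly monotone manifold,
$$p(H)\geq\frac1r\sum_i\dim H_i(M;\varrho)$$
for every representation $\varrho:G\to GL(r,\mathbb F)$ over a field. Apply this to the simple modules and use (5).

(2) Apply Theorem 5.1 to the manifold $M$ of Theorem 4.1. The product $M\times S^2$ has fundamental group $G$. It is spin, so $c_1$ takes only even values. In dimension $8$, weak monotonicity can fail only through a class with $c_1(A)=-1$. $\square$

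### 6.2. Powers of the binary icosahedral group

**Theorem 6.2.** *There are a constant $C_0$ and closed weakly monotone $8$-manifolds $M_k$, $k\geq1$, with $\pi_1(M_k)\cong SL_2(\mathbb F_5)^k$, such that:*

1. *each $M_k$ carries a non-degenerate Hamiltonian diffeomorphism with at most $C_0$ fixed points;*
2. *the numbers $d(\pi_1(M_k))$, $D(\pi_1(M_k))$ and $\mathcal M(M_k)$ are all at least $\log_{120}k$.*

*In particular, inequalities (2) and (3) of the Introduction fail for all large $k$.*

*Proof.* The group $I=SL_2(\mathbb F_5)$ is perfect and has the presentation
$$\langle s,t\mid(st)^2=s^3=t^5\rangle$$
with two generators and two relations. Hence its normalized Betti numbers $\beta_1$ and $\beta_2$ are at most $2$ for every module. They vanish for the trivial module.

After extension of scalars to $\overline{\mathbb F}_\ell$, a simple $I^k$-module becomes a direct sum of tensor products $S_1\otimes\dots\otimes S_k$ of simple $I$-modules. For such a product, the Künneth formula gives
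$$\sum_i\beta_i(I^k;S_1\otimes\dots\otimes S_k)\,x^i=\prod_{j=1}^k\ \sum_i\beta_i(I;S_j)\,x^i .$$
Modulo $x^3$, a trivial $S_j$ contributes the factor $1$. A non-trivial $S_j$ contributes $ax+a'x^2$ with $0\leq a,a'\leq2$.

If the number of non-trivial factors is $0$, $1$, $2$ or more, the sum $\beta_0+\beta_1+\beta_2$ is therefore at most $1$, $4$, $4$ or $0$, respectively. Thus $h(I^k)\leq4$. The first assertion follows from Theorem 6.1 with $C_0=4C$.

The $k$ projections $I^k\to I$ are distinct homomorphisms, and each is determined by its values on a generating set. So $k\leq120^{\,d(I^k)}$. Finally, both $D(\pi_1(M_k))$ and $\mathcal M(M_k)$ are at least $d(\pi_1(M_k))$. $\square$

**Remark 6.3.** Taking the product with a generic rotation of $\mathbb{CP}^j$ multiplies the number of fixed points by $j+1$. So (2) and (3) fail in every even dimension at least $8$. Our method does not decide them in dimensions $4$ and $6$.

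**Remark 6.4.** We have not tried to optimize $C$, and we do not determine the order of $\mathbf p(G)$ for infinite groups. In Theorem 6.1(1), weak monotonicity enters only through the inequality quoted from [OP]. A version of [BX2] with local coefficients would remove this hypothesis; we do not prove such a version here.
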